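\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{BddProb}{Boundedness Problem}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dto}{\dashrightarrow}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\hvol}{\widehat{\operatorname{vol}}}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}
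\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\gr}{gr}

\numberwithin{equation}{section}

\begin{document}

\title[On the Boundedness of Singularities in the MMP]{On the Boundedness of Singularities in the Minimal Model Program}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a projective klt pair of dimension at most $4$. We show that the local volumes of all singularities occurring in all of its minimal model programs are bounded away from zero. No positivity is required of the boundary or of the log canonical divisor. The proof has two ingredients. In every dimension, a lower bound for the local volumes before a step of the program yields a lower bound after it. In dimension at most $4$, the number of steps is bounded independently of all choices.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

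\section{Introduction}

All varieties below are complex. The remaining conventions are fixed in Section \ref{section:prelim}.

The local volume $\hvol(x,X,B)$ of a klt singularity was defined by Li \cite{Li18}. It is a positive real number, and a lower bound for it is a strong restriction on the singularity. For instance, such a bound controls the Cartier index of every $\Q$-Cartier Weil divisor \cite{XZ21}, and it confines the K-semistable degeneration of the singularity to a bounded family \cite{XZ24}. Bounds on indices and discrepancies carry less information: the terminal Gorenstein points $xy=z^k+w^k$ have local volumes tending to zero.

The Minimal Model Program (MMP) creates new singularities at every step. Moreover, a pair may have infinitely many negative extremal rays, and hence infinitely many different MMPs. This leads to the following question, cf.\ \cite{HQZ25} and \cite[Problem 35]{XZ26}.

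\begin{BddProb}
Let $(X,B)$ be a projective klt pair. Is there an $\varepsilon>0$ such that $\hvol(x',X',B')\geq\varepsilon$ for every pair $(X',B')$ occurring in some $(K_X+B)$-MMP and every closed point $x'\in X'$?
\end{BddProb}

Let us summarize what is known. Han, Qi and Zhuang \cite{HQZ25} gave an affirmative answer for pairs of log general type, and Hashizume \cite{Has26} applied their method to pairs with big boundary. The method follows the volume and the log canonical thresholds of one big divisor along the whole MMP, so bigness is essential to it. In general, an affirmative answer would make minimal log discrepancies discrete along the MMP. By Shokurov's argument \cite{Sho04} and Landi's results on minimal log discrepancies \cite{Lan26}, it would therefore imply the termination of flips.

Termination is known for klt threefolds \cite{Kaw92}, where there are also bounds on the number of steps \cite{CZ14,HLZ25}. For fourfolds, after \cite{KMM87,Fuj04,AHK07} and other work, it was recently obtained for all rational boundaries in \cite{Ope26}. However, the termination of each individual MMP gives no bound that is valid for all of them. We are not aware of an earlier answer to the Boundedness Problem for arbitrary klt pairs even in dimension $3$.

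\medskip

Our main result settles the problem up to dimension $4$.

\begin{thm}\label{thm:main}
Let $(X,B)$ be a projective klt pair of dimension at most $4$. Then there exists $\varepsilon>0$ such that $\hvol(x',X',B')\geq\varepsilon$ for every pair $(X',B')$ obtained from $(X,B)$ by finitely many steps of a $(K_X+B)$-MMP and every closed point $x'\in X'$.
\end{thm}

Here $B$ is an $\R$-divisor, $X$ need not be $\Q$-factorial, and a step may contract an extremal face of any dimension, see Definition \ref{dfn:step}.

The argument runs as follows. We first control a single step, in any dimension and by purely local data.

\begin{thm}\label{thm:onestep}
Let $n$ be a positive integer, $\Gamma\subseteq(0,1)$ a finite set and $\varepsilon>0$. Then there exists $\varepsilon'>0$, depending only on $n$, $\Gamma$ and $\varepsilon$, with the following property.

Let $(X,B)\dto(X',B')$ be a step of the MMP, where $(X,B)$ is an $n$-dimensional projective klt pair with coefficients in $\Gamma$. If all local volumes of $(X,B)$ are at least $\varepsilon$, then all local volumes of $(X',B')$ are at least $\varepsilon'$.
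\end{thm}

As in \cite{HQZ25}, we bound a local volume by exhibiting a large linear system all of whose members have controlled log canonical thresholds. Our linear systems lie in the anticanonical ring of the contraction, which also underlies the weighted volume of Sun and Zhang \cite{SZ24}. They are constructed from Koll\'ar's effective base point freeness \cite{Kol93} and Zhuang's uniform Izumi inequality \cite{Zhu24}.

We then bound the number of steps.

\begin{thm}\label{thm:length}
Let $(X,B)$ be a projective klt pair of dimension at most $4$. Then there exists an integer $\ell_0$ such that no $(K_X+B)$-MMP has more than $\ell_0$ steps.
\end{thm}

The proof uses a version of the weighted difficulty of Alexeev, Hacon and Kawamata \cite{AHK07}, which goes back to Shokurov \cite{Sho85}, evaluated on terminalizations as in \cite{Kaw92}. For the weights that detect flips, the difficulty is not visibly non-negative, and we bound it from below by topology. It may also jump up at a bounded number of steps, and Theorem \ref{thm:onestep} is what controls these jumps. We do not use \cite{Ope26}, and we claim no novelty for termination itself; what we need is the uniformity.

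Theorem \ref{thm:main} follows at once from Theorems \ref{thm:onestep} and \ref{thm:length}. It has the following consequence.

\begin{cor}\label{cor:consequences}
Let $(X,B)$ be a projective klt pair of dimension at most $4$, and let $(X',B')$ range over the pairs occurring in all $(K_X+B)$-MMPs.
\begin{enumerate}[\rm(i)]
\item There is a positive integer $r$ such that $rD$ is Cartier for every $\Q$-Cartier Weil divisor $D$ on every $X'$.
\item If $B$ is a $\Q$-divisor, then the local volumes of the pairs $(X',B')$ form a finite set.
\end{enumerate}
\end{cor}

We do not solve the Boundedness Problem in dimension $5$ or higher. There, Theorem \ref{thm:onestep} bounds the local volumes on all models reached within a given number of steps. It thus reduces the problem to the analog of Theorem \ref{thm:length}.

\medskip

\textit{Structure of the paper}: Section \ref{section:prelim} contains the definitions, the results that we quote and the formal properties of the difficulty. Theorem \ref{thm:onestep} is proved in Section \ref{section:onestep}. Section \ref{section:lower} provides the lower bounds for the difficulty, and Section \ref{section:proofs} completes the proofs of the other results.

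\section{Preliminaries}\label{section:prelim}

We follow \cite{KM98}, except that boundaries are $\R$-divisors. We write $A_{X,B}(v)$ for the log discrepancy of a real valuation $v$ with respect to a pair $(X,B)$, and $A_{X,B}(E)$ when $v=\ord_E$. A pair is \emph{terminal} if it is klt and $A_{X,B}(E)>1$ for every exceptional divisor $E$ over $X$. A \emph{terminalization} of a klt pair $(X,B)$ is a $\Q$-factorial terminal pair $(Y,\Delta)$ with a crepant projective birational morphism to $(X,B)$. It exists by \cite[Corollary 1.4.3]{BCHM10}, and the prime divisors on $Y$ are exactly those with $A_{X,B}\leq1$. Unless otherwise indicated, cohomology has rational coefficients.

Let $V$ be a projective variety with normalization $V^\nu$, and let $\widetilde V\to V^\nu$ be a projective resolution. We set
\[
\rho(V):=\dim N^1(\widetilde V)-\#\{\text{exceptional prime divisors of }\widetilde V\to V^\nu\}.
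\]
This does not depend on the resolution. It is non-negative, because exceptional divisors are linearly independent in $N^1(\widetilde V)$. A birational contraction $V\dto V'$ of normal projective varieties contracts exactly $\rho(V)-\rho(V')$ prime divisors.

\subsection{Steps of the MMP}

\begin{dfn}\label{dfn:step}
Let $(X,B)$ be a projective klt pair. A \emph{step of the MMP} $(X,B)\dto(X',B')$ is given by birational morphisms $f\colon X\to Z$ and $f'\colon X'\to Z$ of normal projective varieties such that
\begin{itemize}
\item $f$ is not an isomorphism and $-(K_X+B)$ is $f$-ample, and
\item $f'$ is small and $K_{X'}+B'$ is $f'$-ample, where $B'$ is the pushforward of $B$.
\end{itemize}
We allow $f'$ to be an isomorphism, so both flips and divisorial contractions are steps.
\end{dfn}

Let $\Sigma\subseteq X$ and $\Sigma'\subseteq X'$ be the preimages of the locus in $Z$ over which $f$ is not an isomorphism. Then $X\setminus\Sigma\simeq X'\setminus\Sigma'$, and $\Sigma'$ has codimension at least $2$. By \cite[Lemma 3.38]{KM98} we have
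\begin{equation}\label{eq:monotone}
A_{X,B}\leq A_{X',B'},
\end{equation}
with strict inequality for every divisor whose center on $X'$ lies in $\Sigma'$. In particular, the pullbacks of $K_X+B$ and $K_{X'}+B'$ to the normalized graph of $X\dto X'$ are different. Any component of their difference maps finitely to $\Sigma\times\Sigma'$. Hence, as in \cite[Lemma 5-1-17]{KMM87},
\begin{equation}\label{eq:dimension}
\dim\Sigma+\dim\Sigma'\geq\dim X-1.
\end{equation}

We call an irreducible component $V$ of $\Sigma'$ of codimension $2$ in $X'$ a \emph{new subvariety} of the step. It is \emph{of the first kind} if some divisor $E$ with center $V$ has $A_{X',B'}(E)\leq1$, and \emph{of the second kind} otherwise. In the latter case, $X'$ is smooth at the generic point of $V$ by \cite[Theorem 4.5]{KM98}. We then denote by $E_V$ the divisor obtained by blowing up this point, so that
\[
A_{X',B'}(E_V)=2-\mult_VB'\in(1,2].
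\]

On terminalizations, a step splits into a decrease of the boundary followed by a birational contraction.

\begin{lem}\label{lem:split}
Let $(X,B)\dto(X',B')$ be a step of the MMP, and let $(Y,\Delta)$ and $(Y',\Delta')$ be terminalizations of the two pairs. Then $Y\dto Y'$ is a birational contraction, and the strict transform $\Delta^\flat$ of $\Delta'$ on $Y$ satisfies
\[
\Delta^\flat\leq\Delta\quad\text{and}\quad A_{Y,\Delta^\flat}\leq A_{Y',\Delta'}.
\]
Moreover, $A_{Y,\Delta^\flat}(E_V)<A_{Y',\Delta'}(E_V)$ for every new subvariety $V$ of the second kind.
\end{lem}

\begin{proof}
Write $A$, $A^\flat$ and $A'$ for the log discrepancies with respect to $\Delta$, $\Delta^\flat$ and $\Delta'$. By \eqref{eq:monotone}, every prime divisor on $Y'$ appears on $Y$, and $\Delta^\flat\leq\Delta$. Take a common resolution $p\colon W\to Y$, $q\colon W\to X'$ on which all the $E_V$ appear, and set
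\[
G:=p^*(K_Y+\Delta^\flat)-q^*(K_{X'}+B').
\]
The coefficient of a prime divisor $P$ in $G$ is $A'(P)-A^\flat(P)$. If $P$ lies on $Y$, this number is $0$ when $P$ survives on $Y'$, and it is $A'(P)-1>0$ otherwise. Furthermore, $-G$ is $p$-nef. By the Negativity lemma \cite[Lemma 3.39]{KM98}, $G$ is effective and its support is a union of fibers of $p$. In particular $A^\flat\leq A'$.

Let $Y^\circ:=Y\setminus p(\Supp G)$. Over $Y^\circ$ the divisor $q^*(K_{X'}+B')$ is $p$-trivial. Since $K_{X'}+B'$ is ample over $Z$, the map $Y\dto X'$ is a morphism on $Y^\circ$.

Suppose that $A^\flat(E_V)=A'(E_V)$. Then $C:=p(E_V)$ meets $Y^\circ$, and it dominates $V$. As $A(E_V)<A'(E_V)=A^\flat(E_V)$, some component $D$ of $\Delta-\Delta^\flat$ contains $C$. This component meets $Y^\circ$, so
\[
A(D)<A^\flat(D)=A'(D)\leq1.
\]
Divisors on $X'$ keep their log discrepancies under the step, so $D$ is exceptional over $X'$. Its center on $X'$ contains $V$ and therefore equals $V$. This is impossible, since $V$ is of the second kind.
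\end{proof}

\subsection{Local volumes}

Let $x$ be a closed point of an $n$-dimensional klt pair $(X,B)$. For a real valuation $v$ centered at $x$, put
\[
\fa_t(v):=\{h\in\OO_{X,x}\mid v(h)\geq t\},\qquad
\vol(v):=\lim_{t\to\infty}\frac{n!}{t^n}\dim_\C\OO_{X,x}/\fa_t(v).
\]
The \emph{local volume} $\hvol(x,X,B)$ is the infimum of $A_{X,B}(v)^n\vol(v)$ over all such $v$ with finite log discrepancy. We write $\hvol(X,B)$ for the infimum of $\hvol(x,X,B)$ over all closed points $x$.

\begin{thm}\label{thm:known}
Let $x$ be a closed point of an $n$-dimensional klt pair $(X,B)$, where $B$ is a $\Q$-divisor.
\begin{enumerate}[\rm(i)]
\item \cite[Theorem 1.3]{Xu20} The local volumes of $(X,B)$ take finitely many values. In particular $\hvol(X,B)>0$.
\item \cite[Corollary 1.4]{XZ21} The Cartier index at $x$ of any $\Q$-Cartier Weil divisor is at most $n^n/\hvol(x,X,B)$.
\item \cite[Lemma 3.4]{Zhu24} There is a constant $c>0$, depending only on $n$, such that the following holds. If $v_0$ is centered at $x$, $A_{X,B}(v_0)=1$ and $\vol(v_0)\leq2\,\hvol(x,X,B)$, then
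\[
\lct_x(X,B;\operatorname{div}h)\geq\frac{c}{v_0(h)}\quad\text{for all }0\neq h\in\fm_x.
\]
\end{enumerate}
\end{thm}

Real coefficients are handled by the uniform rational polytopes of Han, Liu and Shokurov.

\begin{thm}[{\cite[Theorem 5.6]{HLS19}}]\label{thm:polytope}
Fix $n$ and a finite set $\Gamma\subseteq(0,1)$. There exist positive real numbers $\lambda_1,\dots,\lambda_s$ with sum $1$ and maps $\phi_j\colon\Gamma\to\Q\cap[0,1]$ with $\sum_j\lambda_j\phi_j(\gamma)=\gamma$ for all $\gamma\in\Gamma$, such that the following holds. If $(X,B)$ is an $n$-dimensional lc pair with coefficients in $\Gamma$, and $B^j$ is obtained by applying $\phi_j$ to the coefficients of $B$, then each $(X,B^j)$ is an lc pair.
\end{thm}

We call $B^*=\sum_j\lambda_j^*B^j$ an \emph{approximation} of $B$ if the $\lambda_j^*$ are rational numbers with sum $1$ and $\lambda_j/2\leq\lambda_j^*\leq2\lambda_j$. Log discrepancies are affine in the boundary, so
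\begin{equation}\label{eq:approx}
\tfrac12A_{X,B}\leq A_{X,B^*}\leq2A_{X,B}.
\end{equation}
In particular, $\hvol(X,B)>0$ for every klt pair. The second assertion of the next lemma is deduced from the first as in \cite[Section 3]{CT23}.

\begin{lem}\label{lem:index}
Fix $n$, a finite set $\Gamma\subseteq(0,1)$ and $\varepsilon>0$. There exist a positive integer $r$ and a real number $\beta\in(0,1)$ such that, for every $n$-dimensional klt pair $(X,B)$ with coefficients in $\Gamma$ and $\hvol(X,B)\geq\varepsilon$,
\begin{enumerate}[\rm(i)]
\item $rD$ is Cartier for each $\Q$-Cartier Weil divisor $D$, and each $r(K_X+B^j)$ is Cartier;
\item no divisor over $X$ has log discrepancy in $(1-\beta,1)$.
\end{enumerate}
\end{lem}

\begin{proof}
An approximation satisfies $\hvol(X,B^*)\geq2^{-n}\varepsilon$, and the denominators of the $B^j$ are fixed. So (i) follows from Theorem \ref{thm:known}(ii). Consequently, every $A_{X,B}(E)=\sum_j\lambda_jA_{X,B^j}(E)$ lies in $\sum_j\frac{\lambda_j}{r}\Z_{\geq0}$. This set has finitely many elements below $1$, which gives (ii).
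\end{proof}

\subsection{The difficulty}

In this subsection $(Y,\Delta)$ is a projective $\Q$-factorial terminal pair of dimension at least $2$. Then $Y$ is terminal, hence smooth in codimension $2$. For a prime divisor $D$ on $Y$ we write $a_D:=A_{Y,\Delta}(D)$.

Let $C\subseteq\Supp\Delta$ be a subvariety of codimension $2$ in $Y$. We call $C$ \emph{ordinary} if $\Supp\Delta$ is smooth at its generic point, and \emph{special} otherwise. There are finitely many special subvarieties.

Suppose that a component $D$ of $\Delta$ contains $C$ and is smooth at its generic point. Choose regular parameters $y,z$ there with $D=\{y=0\}$. For $k\geq1$, the \emph{$k$-th echo} of $D$ along $C$ is the monomial valuation with weight $k$ on $y$ and weight $1$ on $z$. Its log discrepancy is at most $1+ka_D$. If $C$ is ordinary, then equality holds, and every divisor with center $C$ and log discrepancy less than $2$ is an echo, see \cite[Section 1]{AHK07}.

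Only finitely many exceptional divisors with log discrepancy less than $2$ have a center which is not an ordinary subvariety. Indeed, take a log resolution which is an isomorphism wherever $Y$ and $\Supp\Delta$ are smooth, and on which the strict transform of $\Supp\Delta$ is smooth. Its exceptional divisors have negative coefficients in the crepant boundary. Hence any further exceptional divisor with log discrepancy less than $2$ is a $k$-th echo of the strict transform of some $D$, with $ka_D<1$. Only finitely many of these are centered in the exceptional locus.

\begin{dfn}\label{dfn:difficulty}
A \emph{weight} is a non-increasing function $w\colon[1,\infty)\to[0,1]$ which vanishes on $[2,\infty)$. For $a>0$ set
\[
W(a):=\sum_{k\geq1}w(1+ka).
\]
Thus $W$ is non-increasing, $W(a)\leq1/a$, and $W(a)=0$ for $a\geq1$.

Let $\CC$ be a set consisting of all but finitely many ordinary subvarieties. For a component $D$ of $\Delta$, let $m_\CC(D)$ be the number of prime divisors on $D^\nu$ whose image in $Y$ is not a member of $\CC$. The \emph{difficulty} of $(Y,\Delta)$ with respect to $w$ is
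\[
\delta_w(Y,\Delta):=\rho(Y)+\sum_DW(a_D)\big(\rho(D)-m_\CC(D)\big)+\sum_Ew\big(A_{Y,\Delta}(E)\big).
\]
Here $D$ runs over the components of $\Delta$, and $E$ runs over the exceptional divisors over $Y$ whose center is not a member of $\CC$.

When $\CC$ consists of all ordinary subvarieties, we write $m(D)$ for $m_\CC(D)$. We also set $m(Y,\Delta):=\sum_Dm(D)$.
\end{dfn}

The last sum in the definition of $\delta_w$ has finitely many non-zero terms. Removing from $\CC$ a subvariety of $D$ subtracts $W(a_D)$ from the middle term and adds $W(a_D)$ to the last one. So $\delta_w(Y,\Delta)$ does not depend on $\CC$.

\begin{lem}\label{lem:moves}
Let $w$ be a weight.
\begin{enumerate}[\rm(i)]
\item If $0\leq\Delta^\flat\leq\Delta$ and $a_D^\flat:=A_{Y,\Delta^\flat}(D)$, then
\[
\delta_w(Y,\Delta^\flat)\leq\delta_w(Y,\Delta)+\sum_D\big(W(a_D)-W(a_D^\flat)\big)\,m(D),
\]
where the sum and the numbers $m(D)$ refer to $\Delta$.
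\item Let $(Y',\Delta')$ be another projective $\Q$-factorial terminal pair. Assume that $\varphi\colon Y\dto Y'$ is a birational contraction, that $\Delta$ is the strict transform of $\Delta'$, and that $A_{Y,\Delta}\leq A_{Y',\Delta'}$. Then
\[
\delta_w(Y,\Delta)-\delta_w(Y',\Delta')\geq\sum_E\Big(w\big(A_{Y,\Delta}(E)\big)-w\big(A_{Y',\Delta'}(E)\big)\Big),
\]
where $E$ runs over all exceptional divisors over $Y'$. Every summand is non-negative.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $\CC$ be the set of all ordinary subvarieties of $(Y,\Delta)$. Compute $\delta_w(Y,\Delta^\flat)$ with the subset $\CC^\flat$ of those contained in $\Supp\Delta^\flat$. A divisor whose center is a member of $\CC\setminus\CC^\flat$ has $A_{Y,\Delta^\flat}\geq2$, and no log discrepancy decreases. Hence the last term in Definition \ref{dfn:difficulty} does not increase. The middle term changes by $\sum_D(W(a_D^\flat)-W(a_D))(\rho(D)-m(D))$, and $\rho(D)\geq0$.

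(ii) Let $\CC$ be the set of ordinary subvarieties at whose generic points $\varphi$ is an isomorphism. Since $\varphi$ is an isomorphism at the generic point of each component $D$ of $\Delta$, we may use $\CC$ on both sides. Let $\widetilde D$ be a common resolution of $D$ and of its transform on $Y'$. On either side, $\rho(D)-m_\CC(D)$ equals $\rho(\widetilde D)$ minus the number of prime divisors on $\widetilde D$ which are not strict transforms of members of $\CC$. So the middle terms agree.

A divisor whose center is a member of $\CC$ has the same log discrepancy for both pairs. The exceptional divisors over $Y'$ are those over $Y$, together with the $\rho(Y)-\rho(Y')$ divisors contracted by $\varphi$. As $w\leq1$, the inequality follows.
\end{proof}

\section{Local Volumes after One Step}\label{section:onestep}

This section is devoted to Theorem \ref{thm:onestep}. We first find a bounded anticanonical multiple which separates jets over $Z$. We then use it to produce many anticanonical divisors that are mildly singular at a prescribed point of $X$. Finally, we transport these divisors to $X'$.

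\begin{proof}[Proof of Theorem \ref{thm:onestep}]
Let $f\colon X\to Z$ and $f'\colon X'\to Z$ be the morphisms defining the step. We use the notation of Theorem \ref{thm:polytope}, and we let $r$ be as in Lemma \ref{lem:index}.

\medskip

\textbf{Step 1}: We find an approximation $B^*=\sum_j\lambda_j^*B^j$ such that $-(K_X+B^*)$ is $f$-ample and the $\lambda_j^*$ depend only on $n$, $\Gamma$ and $\varepsilon$.

The cone $\overline{NE}(X/Z)$ is spanned by finitely many extremal rays. In such a ray, take a curve $C$ of minimal degree with respect to an ample Cartier divisor, and set $d_j:=-(K_X+B^j)\cdot C$. Then $d_j\in\frac1r\Z$. We have $d_j\leq2n$ by the bound on lengths of extremal rays of lc pairs \cite[Theorem 1.1]{Fuj11}. We also have $\sum_j\lambda_jd_j>0$. Only finitely many vectors $(d_1,\dots,d_s)$ satisfy these three conditions. It suffices to choose $(\lambda_j^*)$ so close to $(\lambda_j)$ that $\sum_j\lambda_j^*d_j>0$ for all of them.

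\medskip

\textbf{Step 2}: Fix a closed point $x'\in X'$, and replace $Z$ by an affine neighborhood of $f'(x')$. We find an integer $N>0$, depending only on $n$, $\Gamma$ and $\varepsilon$, such that $L:=-N(K_X+B^*)$ is Cartier and
\begin{equation}\label{eq:jets}
H^0(X,dL)\longrightarrow\OO_X(dL)\otimes\OO_{X,x}/\fm_x^d
\end{equation}
is surjective for all closed points $x\in X$ and all $d\geq1$.

The pair $(X,B^*)$ is klt by \eqref{eq:approx}, and a bounded multiple of $-(K_X+B^*)$ is an ample Cartier divisor. By effective base point freeness (\cite[Theorem 1.1]{Kol93}; see \cite{Fuj09} for the relative version), a further multiple $H$ is globally generated, where the factor depends only on $n$. Kawamata--Viehweg vanishing gives $H^i(X,kH)=0$ for $i>0$ and $k\geq0$. Since $kH$ is globally generated, we also get $H^i(X,\fm_x\otimes\OO_X(kH))=0$ in the same range.

By Castelnuovo--Mumford regularity, $\fm_x\otimes\OO_X(L)$ is therefore globally generated for $L:=(n+1)H$. So $L$ has a section which does not vanish at $x$, as well as sections which generate $\fm_x$. Taking products of $d$ of these sections shows that \eqref{eq:jets} is surjective.

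\medskip

\textbf{Step 3}: Let $x\in X$ be a closed point, and let $c$ be the constant from Theorem \ref{thm:known}(iii). We construct subspaces $V_d\subseteq H^0(X,dL)$ such that
\begin{equation}\label{eq:size}
\lim_{d\to\infty}\frac{n!}{d^n}\dim V_d\geq\Big(\frac c2\Big)^n\varepsilon,
\end{equation}
and such that $(X,B^*+\frac1dD_s)$ is lc near $x$ for the divisor $D_s$ of every non-zero $s\in V_d$.

Choose a valuation $v_0$ centered at $x$ with $A_{X,B^*}(v_0)=1$ and $\vol(v_0)\leq2\,\hvol(x,X,B^*)$. By \eqref{eq:approx} we have $\vol(v_0)\geq2^{-n}\varepsilon$. A Cartier divisor through $x$ has log canonical threshold at most $1$, so Theorem \ref{thm:known}(iii) shows that $v_0(h)\geq c$ for all $h\in\fm_x$. Thus $\fm_x^d\subseteq\fa_{cd}(v_0)$.

Trivialize $L$ near $x$. By \eqref{eq:jets}, there is a subspace $V_d\subseteq H^0(X,dL)$ which maps isomorphically onto $\OO_{X,x}/\fa_{cd}(v_0)$. Then \eqref{eq:size} holds. Every non-zero $s\in V_d$ satisfies $v_0(s)<cd$, and hence $\lct_x(X,B^*;D_s)\geq1/d$ by Theorem \ref{thm:known}(iii).

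\medskip

\textbf{Step 4}: Let $v$ be a valuation centered at $x'$ with $a:=A_{X',B'}(v)<\infty$. Since $f$ is proper, $v$ has a center on $X$. Apply Step 3 to a closed point $x$ of this center. For $0\neq s\in V_d$, the inequalities \eqref{eq:approx} and \eqref{eq:monotone} give
\[
v(D_s)\leq d\,A_{X,B^*}(v)\leq2d\,A_{X,B}(v)\leq2da.
\]

Let $B'^*$, $L'$ and $D_s'$ be the pushforwards of $B^*$, $L$ and $D_s$ to $X'$. Then $B'^*$ is an approximation of $B'$. In particular, $L'$ is $\Q$-Cartier and $A_{X',B'^*}(v)\leq2a$. The divisor $K_X+B^*+\frac1{dN}D_s$ is $\Q$-linearly trivial, so the pairs $(X,B^*+\frac1{dN}D_s)$ and $(X',B'^*+\frac1{dN}D_s')$ have the same log discrepancies. Therefore
\[
v(D_s')=v(D_s)+dN\big(A_{X',B'^*}(v)-A_{X,B^*}(v)\big)\leq2d(N+1)a.
\]

As $X\dto X'$ is a birational contraction, $V_d$ is a subspace of $H^0(X',dL')$. When $dL'$ is Cartier, the last inequality shows that $V_d$ injects into $\OO_{X',x'}/\fa_t(v)$ for $t=2d(N+1)a+1$. Letting $d$ tend to infinity through such values and using \eqref{eq:size}, we obtain
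\[
a^n\vol(v)\geq\Big(\frac{c}{4(N+1)}\Big)^n\varepsilon.
\]
The right-hand side is the required $\varepsilon'$.
\end{proof}

\section{Lower Bounds for the Difficulty}\label{section:lower}

Let $(Y,\Delta)$ be a projective $\Q$-factorial terminal pair of dimension $n\geq2$. We consider two kinds of weights. A piecewise linear weight controls the number $m(Y,\Delta)$, see Proposition \ref{prop:linear}. A step function detects new subvarieties, and the corresponding difficulty is bounded from below in Proposition \ref{prop:step}. Both results start from the following estimate.

A \emph{branch} along a special subvariety $C$ is a prime divisor on the normalization of a component of $\Delta$ which maps onto $C$. Its \emph{coefficient} is the coefficient of that component in $\Delta$. The total number of branches is $m(Y,\Delta)$.

\begin{lem}\label{lem:local}
Let $C$ be a special subvariety whose branches have coefficients $b_1\geq\dots\geq b_k$, and let $\mu:=\mult_C\Delta$. Then $\sum_jb_j\leq\mu<1$, and $\mu\geq2b_1$ if $k=1$. For a weight $w$, put $e_w(C):=w(2-\mu)-\sum_jw(2-b_j)$. Then
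\[
\delta_w(Y,\Delta)\geq\sum_DW(a_D)\rho(D)+\sum_{C\text{ special}}e_w(C)+\sum_Ew\big(A_{Y,\Delta}(E)\big),
\]
where $E$ runs over the divisors whose center has codimension at least $3$.
\end{lem}

\begin{proof}
The blow-up of $C$ has log discrepancy $2-\mu$, so $\mu<1$. The multiplicity of a component along $C$ is at least the number of its branches along $C$. If $k=1$, then the only component containing $C$ is singular along $C$. This proves the first assertion.

For the second, it suffices to show that the divisors with center $C$ have total weight at least $\sum_jW(1-b_j)+e_w(C)$. The blow-up of $C$ contributes $w(2-\mu)$. We have $W(1-b_j)=w(2-b_j)$ unless $b_j>1/2$. The latter can happen only for $j=1$, and then the corresponding component is smooth at the generic point of $C$. Its $l$-th echoes for $l\geq2$ contribute at least $W(1-b_1)-w(2-b_1)$.
\end{proof}

\begin{prop}\label{prop:linear}
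Assume that all non-zero coefficients of $\Delta$ are at least $\beta\in(0,1)$, and let $w(t):=\max\{2-\beta/2-t,0\}$. Then
\[
\delta_w(Y,\Delta)\geq\frac\beta4\,m(Y,\Delta).
\]
\end{prop}

\begin{proof}
In the notation of Lemma \ref{lem:local},
\[
e_w(C)=\Big(\mu-\sum_jb_j\Big)+(k-1)\frac\beta2.
\]
This is at least $\beta$ if $k=1$, and at least $k\beta/4$ if $k\geq2$. Now sum over $C$.
\end{proof}

For step functions the numbers $e_w(C)$ can be negative. They will be compensated in part by divisors over the singular locus of $Y$, which the next lemma provides. Let $j\colon Y_\sm\to Y$ be the inclusion of the smooth locus. Fix an algebraic Whitney stratification of $Y$ with connected strata and with open stratum $Y_\sm$. For a component $S$ of $\Sing Y$ of codimension $3$ in $Y$, let $S^\circ$ be its dense stratum and set
\[
\sigma(S):=\dim H^0(S^\circ,R^3j_*\Q).
\]

\begin{lem}\label{lem:codim3}
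There are at least $\sigma(S)$ divisors $E$ over $Y$ with center $S$ such that $A_{Y,0}(E)=2$ and $\ord_ED\geq1$ for every prime divisor $D\supseteq S$.
\end{lem}

\begin{proof}
Let $\eta$ be the generic point of $S$, and let $R^h\subseteq R^{sh}$ be the henselization and the strict henselization of $\OO_{Y,\eta}$. Let $P$ be the punctured spectrum of $R^{sh}$, and let $G$ be the absolute Galois group of $\C(S)$. By the comparison theorem for \'etale cohomology, $\sigma(S)=\dim H^3(P,\Q_\ell)^G$.

Lift a transcendence basis of $\C(S)$ to $\OO_{Y,\eta}$. This exhibits $R^{sh}$ as the henselian local ring of a closed point of a terminal threefold over $\overline{\C(S)}$, a field abstractly isomorphic to $\C$. Such a singularity is isolated and rational. Hence $\Pic(P)$ is finitely generated, and the first Chern class gives an isomorphism $\Pic(P)\otimes\Q_\ell\simeq H^2(P,\Q_\ell)$. This is \cite[Satz 6.1]{Fle81}, since the henselian and analytic class groups agree by Artin approximation.

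This isomorphism is $G$-equivariant, as is the duality between $H^2(P,\Q_\ell)$ and $H^3(P,\Q_\ell)$. (Tate twists are trivial, because $\C\subseteq\C(S)$.) The group $G$ acts on $\Pic(P)$ through a finite quotient. We conclude that $\sigma(S)$ is the rank of $\Pic(P)^G$. Taking sums of Galois conjugates, we obtain $\sigma(S)$ Weil divisors whose classes are linearly independent in the class group of $R^h$.

These divisors are defined on an affine \'etale neighborhood $(Y_1,\eta_1)\to(Y,\eta)$ with trivial residue field extension. Let $Y_2\to Y_1$ be a small $\Q$-factorialization \cite[Corollary 1.4.3]{BCHM10}. Its fiber over $\eta_1$ has dimension at most $1$, and it contains at least $\sigma(S)$ irreducible curves. Otherwise, a non-trivial combination of the strict transforms of our divisors would be numerically trivial over a neighborhood of $\eta_1$. By the Base point free theorem, the same combination on $Y_1$ would be $\Q$-Cartier at $\eta_1$, contradicting independence.

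The generic point of each of these curves has codimension $2$ in the terminal variety $Y_2$, so it is a smooth point. Blowing it up gives a divisor $E$ with log discrepancy $2$. If $D\supseteq S$, then the pullback of $D$ to $Y_2$ is an integral divisor containing the whole fiber, and so $\ord_ED\geq1$.

Finally, $\OO_{Y,\eta}$ and $\OO_{Y_1,\eta_1}$ have the same completion. Hence the valuations $\ord_E$ restrict to distinct divisorial valuations of $\C(Y)$, with the same value groups and the same log discrepancies.
\end{proof}

For $\theta\in(1,2]$, let $w_\theta$ be the characteristic function of $[1,\theta)$. We denote the associated quantities by $W_\theta$ and $\delta_\theta$. Let $T_\theta$ be the union of the components $D$ of $\Delta$ with $W_\theta(a_D)\neq0$, that is, with $1+a_D<\theta$. Set
\[
h_\theta(Y,\Delta):=b_2(Y_\sm\setminus T_\theta).
\]

\begin{prop}\label{prop:step}
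For every $\theta\in(1,2]$ we have
\begin{enumerate}[\rm(i)]
\item $\delta_\theta(Y,\Delta)\geq-h_\theta(Y,\Delta)$, and
\item $h_\theta(Y,\Delta)\leq\big(b_2(\widetilde Y)-\rho(\widetilde Y)\big)+\rho(Y)+\sum_Db_1(\widetilde D)+m(Y,\Delta)$.
\end{enumerate}
Here $\widetilde Y$ and $\widetilde D$ are projective resolutions of $Y$ and of the components $D$ of $\Delta$. The numbers $b_2(\widetilde Y)-\rho(\widetilde Y)$ and $b_1(\widetilde D)$ are birational invariants.
\end{prop}

\begin{proof}
Write $T=T_\theta$. Let $u$ be the number of special subvarieties contained in $T$, and put
\[
\kappa:=\sum_{D\subseteq T}\big(m(D)-\rho(D)\big)-u,\qquad\sigma:=\sum_{S\subseteq T}\sigma(S),
\]
where $S$ runs over the components of $\Sing Y$ of codimension $3$ contained in $T$.

\medskip

\textbf{Step 1}: We show that $\delta_\theta(Y,\Delta)\geq\sigma-\kappa$.

Let $C$ be special, and let $k_C$ be the number of its branches that belong to components of $T$. Then $e_{w_\theta}(C)=1-k_C$ if $k_C\geq1$, and $e_{w_\theta}(C)\geq0$ if $k_C=0$. Moreover, $\sum_Ck_C=\sum_{D\subseteq T}m(D)$. If $S\subseteq D\subseteq T$, then the divisors from Lemma \ref{lem:codim3} satisfy $A_{Y,\Delta}(E)\leq1+a_D<\theta$. The claim now follows from Lemma \ref{lem:local}.

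\medskip

\textbf{Step 2}: We estimate the cohomology group with supports $H^3_T(Y_\sm)$.

Let $T^\circ$ be the smooth locus of $T\cap Y_\sm$ with all special subvarieties removed. It is a disjoint union of dense open subsets $D^\circ\subseteq D$. Its complement in $T\cap Y_\sm$ has codimension at least $2$ in $Y_\sm$, and has exactly $u$ components of codimension $2$. So there is an exact sequence of mixed Hodge structures
\[
0\to H^3_T(Y_\sm)\to\bigoplus_{D\subseteq T}H^1(D^\circ)(-1)\to\Q(-2)^{\oplus u}.
\]

Choose $\widetilde D$ to be a compactification of $D^\circ$ with simple normal crossing boundary. The boundary consists of the exceptional divisors of $\widetilde D\to D^\nu$ and $m(D)$ further components. The space $\gr^W_2H^1(D^\circ)$ is the space of linear relations among the classes of the boundary components in $N^1(\widetilde D)$. Its dimension therefore lies between $m(D)-\rho(D)$ and $m(D)$. We obtain
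\begin{equation}\label{eq:supports}
\dim\gr^W_4H^3_T(Y_\sm)\geq\kappa,\qquad
\dim H^3_T(Y_\sm)\leq\sum_{D\subseteq T}\big(b_1(\widetilde D)+m(D)\big).
\end{equation}

\medskip

\textbf{Step 3}: We use the exact sequence
\begin{equation}\label{eq:les}
H^2(Y_\sm)\to H^2(Y_\sm\setminus T)\to H^3_T(Y_\sm)\to H^3(Y_\sm)
\end{equation}
and two standard facts about intersection cohomology \cite{BBD82}. First, removing a closed subset of codimension greater than $k$ does not change $IH^k$. Second, by the Decomposition theorem, the image of $IH^k(Y)$ in $H^k(Y_\sm)$ lies in the image of $H^k(\widetilde Y)$, and so is pure of weight $k$. Here we take $\widetilde Y\to Y$ to be an isomorphism over $Y_\sm$.

Since $\Sing Y$ has codimension at least $3$, the map $H^2(\widetilde Y)\to H^2(Y_\sm)$ is surjective. It kills the exceptional divisors, so $b_2(Y_\sm)\leq b_2(\widetilde Y)-\rho(\widetilde Y)+\rho(Y)$. Together with \eqref{eq:supports} and \eqref{eq:les}, this proves (ii).

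Let $Y^\circ$ be the union of $Y_\sm$ and all strata $S^\circ$ of codimension $3$. Then $IH^3(Y)=IH^3(Y^\circ)$, and the intersection complex of $Y^\circ$ is a shift of $\tau_{\leq2}Rj_*\Q$. This gives an exact sequence
\[
IH^3(Y)\to H^3(Y_\sm)\to\bigoplus_SH^0(S^\circ,R^3j_*\Q).
\]
Let $I$ be the image of the last map in \eqref{eq:les}. A class in $I$ vanishes on $Y_\sm\setminus T$. If $S\not\subseteq T$, the induced section of the local system $R^3j_*\Q$ on $S^\circ$ thus vanishes at some point, and hence everywhere. It follows that a subspace of $I$ of codimension at most $\sigma$ lies in the image of $IH^3(Y)$. Hence $\dim\gr^W_4I\leq\sigma$.

By \eqref{eq:supports} and \eqref{eq:les} we get $\kappa\leq h_\theta(Y,\Delta)+\sigma$. In view of Step 1, this proves (i).
\end{proof}

\section{Proofs of the Main Results}\label{section:proofs}

We now prove Theorem \ref{thm:length}, and then deduce Theorem \ref{thm:main} and Corollary \ref{cor:consequences}. The length of an MMP in dimension at most $4$ is controlled by the number of new subvarieties. Those of the first kind are counted in Lemma \ref{lem:firstkind}. Those of the second kind are counted by the difficulties $\delta_\theta$, whose upward jumps are limited by Lemma \ref{lem:branches}.

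Fix a projective klt pair $(X,B)$ of dimension $n\geq2$ and a terminalization $(Y_0,\Delta_0)$ of it. Let $\Gamma$ be the set of non-zero coefficients of $B$, and let $\alpha>0$ be the smallest log discrepancy of a divisor over $(X,B)$. We consider finite sequences of steps
\begin{equation}\label{eq:sequence}
(X,B)=(X_0,B_0)\dto(X_1,B_1)\dto\cdots\dto(X_\ell,B_\ell).
\end{equation}
We refer to $X_i\dto X_{i+1}$ as step $i$. We write $A_i:=A_{X_i,B_i}$, choose terminalizations $(Y_i,\Delta_i)$, and set $m_i:=m(Y_i,\Delta_i)$. By Lemma \ref{lem:split}, the numbers $\rho(Y_i)$ do not increase, and each component of $\Delta_i$ is the transform of a component of $\Delta_0$. A \emph{constant} is a number which does not depend on the sequence \eqref{eq:sequence}.

\begin{lem}\label{lem:firstkind}
The total number of new subvarieties of the first kind in \eqref{eq:sequence} is bounded by a constant.
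\end{lem}

\begin{proof}
Let $V\subseteq X_{i+1}$ be new of the first kind. We claim that there is a divisor $E$ with center $V$ and $A_{i+1}(E)\in\Lambda$, where $\Lambda\subseteq(0,1]$ is a finite set independent of the sequence.

If $X_{i+1}$ is smooth at the generic point of $V$, then $\mult_VB_{i+1}\geq1$ by \cite[Theorem 4.5]{KM98}. This multiplicity is less than $2$ and is a sum of elements of $\Gamma$. So the blow-up of $V$ has the required property.

Otherwise, consider the minimal resolution at the generic point of $V$. Its exceptional divisors have log discrepancy at most $1$, so there are at most $\rho(Y_{i+1})\leq\rho(Y_0)$ of them. On the minimal resolution of a general transversal surface germ, each of them cuts out one monodromy orbit of exceptional curves. The dual graph of a klt surface singularity is either a chain or a tree with a single fork, of valency $3$. Hence the orbits have at most three elements, and the germ has at most $3\rho(Y_0)$ exceptional curves $C_k$.

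Let $a_k\in[\alpha,1]$ be their log discrepancies, and let $\widetilde B$ be the strict transform of the boundary. By adjunction,
\[
a_k(-C_k^2)+\widetilde B\cdot C_k+\sum_{l\neq k}(1-a_l)\,C_l\cdot C_k=2.
\]
Thus $-C_k^2\leq2/\alpha$, and $\widetilde B\cdot C_k$ is a sum of elements of $\Gamma$ which is less than $2$. There are finitely many possibilities for these data and for the dual graph, and they determine the $a_k$. This proves the claim.

Every such $E$ is a divisor on $Y_0$ which is exceptional over $X_\ell$, so at most $\rho(Y_0)$ different divisors occur. Each time $E$ occurs, its log discrepancy strictly increases to a value in $\Lambda$. The total number is therefore at most $\rho(Y_0)\cdot\#\Lambda$.
\end{proof}

\begin{lem}\label{lem:branches}
For every $k\geq0$ there is a constant $M(k)$ such that $m_i\leq M(k)$ for all $i\leq\min\{k,\ell\}$.
\end{lem}

\begin{proof}
We have $\hvol(X,B)>0$. Applying Theorem \ref{thm:onestep} $k$ times, we find a positive constant which bounds $\hvol(X_i,B_i)$ from below for $i\leq k$. By Lemma \ref{lem:index}(ii), there is a constant $\beta\in(0,1)$ such that the non-zero coefficients of these $\Delta_i$ are at least $\beta$.

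Let $w$ be the weight from Proposition \ref{prop:linear}. By that proposition and Lemmata \ref{lem:split} and \ref{lem:moves}, for $i<\min\{k,\ell\}$ we have
\[
\delta_w(Y_{i+1},\Delta_{i+1})\leq\delta_w(Y_i,\Delta_i)+\frac{m_i}\alpha\leq\Big(1+\frac4{\alpha\beta}\Big)\delta_w(Y_i,\Delta_i).
\]
Using Proposition \ref{prop:linear} once more, we may take
\[
M(k):=\frac4\beta\Big(1+\frac4{\alpha\beta}\Big)^k\delta_w(Y_0,\Delta_0).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:length}]
We may assume that $2\leq n\leq4$ and that the function $M$ is non-decreasing. Consider a sequence \eqref{eq:sequence}. Let $\nu_i$ be the number of new subvarieties of step $i$, and let $\nu_i'$ be the number of those of the second kind.

\medskip

\textbf{Step 1}: Following \cite[Theorem 5-1-15]{KMM87}, we show that
\begin{equation}\label{eq:cycles}
\ell\leq b_{2n-4}(X)+2\sum_{i<\ell}\nu_i.
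\end{equation}

For an $n$-dimensional variety $U$, let $z(U)$ be the dimension of the subspace of the Borel--Moore homology group $H^{BM}_{2n-4}(U)$ spanned by subvarieties. Let $U_i=X_i\setminus\Sigma\simeq X_{i+1}\setminus\Sigma'$ be the open set which step $i$ does not change. The localization sequence gives
\[
z(X_{i+1})\leq z(U_i)+\nu_i\quad\text{and}\quad z(U_i)\leq z(X_i).
\]
If $\nu_i=0$, then $\dim\Sigma'\leq n-3$, and \eqref{eq:dimension} gives $\dim\Sigma\geq2\geq n-2$. So $\Sigma$ contains a subvariety of dimension $n-2$. Its class is non-zero on the projective variety $X_i$ and vanishes on $U_i$, whence $z(U_i)<z(X_i)$. In all cases $z(X_{i+1})\leq z(X_i)-1+2\nu_i$. Summing over $i$ gives \eqref{eq:cycles}.

\medskip

\textbf{Step 2}: Consider the finite set
\[
\Theta:=\Big\{2-\sum_{\gamma\in\Gamma}k_\gamma\gamma\ \Big|\ k_\gamma\in\Z_{\geq0}\Big\}\cap(1,2],
\]
and put $\delta_i:=\sum_{\theta\in\Theta}\delta_\theta(Y_i,\Delta_i)$.

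We call step $i$ \emph{critical} if $\rho(Y_{i+1})<\rho(Y_i)$, or if $W_\theta(A_{i+1}(D))<W_\theta(A_i(D))$ for some $\theta\in\Theta$ and some component $D$ of $\Delta_0$. All these quantities are non-negative integers which do not increase with $i$. Hence the number of critical steps is at most a constant $N_0$.

Split step $i$ as in Lemma \ref{lem:split}. If $V$ is new of the second kind, then $\theta:=A_{i+1}(E_V)$ belongs to $\Theta$. By Lemma \ref{lem:split}, the divisor $E_V$ contributes $1$ to the sum in Lemma \ref{lem:moves}(ii), applied to $(Y_i,\Delta_i^\flat)\dto(Y_{i+1},\Delta_{i+1})$ with the weight $w_\theta$. The error term in Lemma \ref{lem:moves}(i) is at most $m_i/\alpha$, and it vanishes if the step is not critical. Therefore
\begin{equation}\label{eq:drop}
\nu_i'\leq\delta_i-\delta_{i+1}+
\begin{cases}
\#\Theta\cdot m_i/\alpha&\text{if step $i$ is critical},\\
0&\text{otherwise}.
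\end{cases}
\end{equation}

\medskip

\textbf{Step 3}: Let $k\in\{0,\dots,\ell\}$ be minimal such that no step $i\geq k$ is critical. We bound $\ell$ in terms of $k$.

The map $Y_k\dto Y_\ell$ is an isomorphism in codimension $1$, and it matches up the divisors $T_\theta$ on both sides for each $\theta\in\Theta$. The second Betti number of a smooth variety does not change when a closed subset of codimension at least $2$ is removed. Thus $h_\theta(Y_\ell,\Delta_\ell)=h_\theta(Y_k,\Delta_k)$. Apply Proposition \ref{prop:step}(i) to $Y_\ell$ and Proposition \ref{prop:step}(ii) to $Y_k$. By Lemma \ref{lem:branches}, we obtain
\[
\delta_\ell\geq-\#\Theta\cdot\big(h+M(k)\big)
\]
for a constant $h$. Summing \eqref{eq:drop} over $i$ now gives
\[
\sum_{i<\ell}\nu_i'\leq\delta_0+\#\Theta\cdot\Big(h+M(k)+\frac{N_0M(k)}\alpha\Big).
\]
Combining this with Lemma \ref{lem:firstkind} and \eqref{eq:cycles}, we find a non-decreasing function $\Phi\colon\Z_{\geq0}\to\Z_{\geq0}$, independent of the sequence, such that $\ell\leq\Phi(k)$.

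\medskip

\textbf{Step 4}: If there is no critical step, then $\ell\leq\Phi(0)$. Otherwise, let $i_1<\dots<i_t$ be the critical steps, where $t\leq N_0$. Apply Step 3 to the initial segments of \eqref{eq:sequence} of lengths $i_1,\dots,i_t$ and $\ell$. This yields
\[
i_1\leq\Phi(0),\qquad i_{p+1}\leq\Phi(i_p+1)\ \text{ for }1\leq p<t,\qquad\ell\leq\Phi(i_t+1).
\]
Hence $\ell$ is bounded by a constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\ell_0$ be as in Theorem \ref{thm:length}. We have $\hvol(X,B)>0$, and all boundaries occurring in a $(K_X+B)$-MMP have coefficients in $\Gamma$. It remains to apply Theorem \ref{thm:onestep} at most $\ell_0$ times.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:consequences}]
Part (i) follows from Theorem \ref{thm:main} and Lemma \ref{lem:index}(i). For (ii), recall that the local volumes of $n$-dimensional klt pairs with coefficients in a fixed finite set of rational numbers are at most $n^n$ and accumulate only at $0$, by \cite{XZ24}. So Theorem \ref{thm:main} leaves finitely many values.
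\end{proof}

\begin{rem}
Suppose that $X$ is smooth of dimension $n\in\{3,4\}$ and that $B=0$. Then all $\Delta_i$ vanish, there are no new subvarieties of the first kind, and $\delta_0=\rho(X)$. By \eqref{eq:cycles} and \eqref{eq:drop} we have $\ell\leq b_{2n-4}(X)+2\rho(X)$. Since $\hvol(X,0)=n^n$, the number $\varepsilon$ in Theorem \ref{thm:main} can then be chosen to depend only on $b_2(X)$ and $b_4(X)$.
\end{rem}

\end{document}
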